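\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{The Hardy--Littlewood formula for sums of two products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\geq 2$. We show that the number of integer solutions of $x_1\cdots x_k\pm y_1\cdots y_k=h$, in a box where all the variables are of size $X^{1/k}$, is
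$$
\mathfrak{S}(h)\,\mathfrak{J}(h/X)\,X+O_k\left(X(\log X)^{-1/500}\right),
$$
uniformly in $h\neq 0$. Here $\mathfrak{S}$ and $\mathfrak{J}$ are the singular series and the singular integral. The proof uses the recent zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k,k'\geq 2$, let $\eta=\pm1$, and let $h$ be a non-zero integer. We study the equation
\begin{equation}
\label{eq}
x_1\cdots x_k+\eta\, y_1\cdots y_{k'}=h.
\end{equation}
Let $X$ be large. By a \emph{shape} we mean a tuple of real numbers whose product is $X$, and each of which is at least $\exp((\log X)^{3/4})$. Given shapes $\M=(M_1,\dots,M_k)$ and $\N=(N_1,\dots,N_{k'})$, and intervals $I_i,I_j'\subset[1/2,2]$, let $R(\M,\N)$ be the number of integer solutions of \eqref{eq} with
$$
x_i/M_i\in I_i,\qquad y_j/N_j\in I_j'
$$
for all $i$ and $j$. The case to keep in mind is $k=k'$, with all the $M_i$ and $N_j$ equal to $X^{1/k}$.

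The circle method predicts the size of $R(\M,\N)$. Let $\gamma_j(d)$ be the probability that a product of $j$ independent uniform residues modulo $d$ is zero, and let $c_d(h)$ be the Ramanujan sum. The singular series of \eqref{eq} is
$$
\mathfrak{S}(h)=\sum_{d=1}^\infty c_d(h)\gamma_{k-1}(d)\gamma_{k'-1}(d),
$$
and it is bounded below by a positive constant (see Section~\ref{sec-main}). Let $\rho$ and $\rho'$ be the densities of the images of Lebesgue measure on $\prod I_i$ and on $\prod I_j'$ under the product maps. The singular integral is
$$
\mathfrak{J}(\xi)=\int_{\mathbb{R}}\rho(\xi-\eta v)\rho'(v)\,\mathrm{d}v .
$$
One expects $R(\M,\N)$ to be close to $\mathfrak{S}(h)\mathfrak{J}(h/X)X$. But for $k=k'$ we have a form of degree $k$ in $2k$ variables. So even square-root cancellation on the minor arcs would leave an error as large as the main term. With one more variable the difficulty disappears, as in the work of Birch, Davenport and Lewis \cite{BDL} on two norm forms and a $k$-th power.

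For $k=k'=2$ the barrier is crossed by means of Kloosterman sums (see \cite{DFI}, \cite{HB}). More generally, if one of the two products has just two factors, then the dispersion method and spectral theory apply (see \cite{Dr}, \cite{Top}). For $k,k'\geq 3$ the equation has been studied through the additive divisor sum
\begin{equation}
\label{add-div}
\sum_{n\leq X}d_k(n)d_{k'}(n+h).
\end{equation}
Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT1}, \cite{MRT2} evaluated this for almost all $h$ in short ranges. Very recently Walsh \cite{W} obtained its leading term for each fixed $h$, with an error $O(X(\log X)^{k+k'-2-\delta})$ for a small $\delta>0$. This is the result closest to ours. However \eqref{add-div} is made up of about $(\log X)^{k+k'-2}$ boxes, each contributing about $X$, and so it gives no asymptotic formula for any one of them. The same is true of the sharper error $O(X(\log X)^{\max\{k,k'\}-2+\varepsilon})$, which Walsh suggests is within reach of his method. He also suggests that shifts $|h|\ll X^{1-\varepsilon}$ could be allowed. For $\eta=1$ one needs $h$ as large as $X$.

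We will prove the expected formula for an individual box and for every $h$.

\begin{theorem}
\label{mthm}
Let $k,k'\geq 2$. For all shapes $\M$, $\N$, all intervals $I_i,I_j'\subset[1/2,2]$ and all integers $h\neq 0$, we have
$$
R(\M,\N)=\mathfrak{S}(h)\,\mathfrak{J}(h/X)\,X+O\left(X(\log X)^{-1/500}\right).
$$
The implied constant depends only on $k$ and $k'$.
\end{theorem}

We have not optimized the exponent $1/500$. A power saving is beyond the method, since integers with no small prime factor can only be discarded. The proof relies on one very recent result, the theorem of OpenAI \cite{OA-qrh} that Dirichlet $L$-functions do not vanish for $\mathrm{Re}(s)>7/8$ (see also \cite{Liu}). This is at present a preprint. It enters only in Lemma~\ref{lem-primes}, and any fixed zero-free half-plane would do after a change of the numerical constants. The other results that we quote are listed in Section~\ref{sec-setup}.

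We never evaluate the count in a balanced box directly. We show that it hardly changes when the shape is changed, and then we count in a very unbalanced box. The comparison rests on a bilinear estimate, Proposition~\ref{prop-T}, whose proof owes a good deal to earlier work. The idea of multiplying the equation by a prime, and then removing the resulting divisibility condition, is due to Tao \cite{T}. Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{P} showed how to do this with traces of high powers of an operator. The device of attaching to each vertex a long list of auxiliary primes comes from OpenAI \cite{OA-graph}, \cite{OA-pd}. Two steps of Section~\ref{sec-trace} have counterparts in \cite{OA-pd}, as explained by Lichtman \cite{Li} (see also Hughes \cite{Hu}). These are the passage from a quadratic form to a trace, and the remark that a returning prime determines the preceding step. Our way of selecting small prime factors is close to those in \cite{Li} and \cite{W}. We also use the Cauchy argument of Daboussi and K\'atai \cite{K}, a simple case of the method of Matom\"aki and Radziwi\l\l\ \cite{MR}, and Hooley's $\Delta$-function \cite{Ho}. What we add is the comparison of shapes, and an arrangement of the Cauchy inequality in which only one prime has to be freed from its divisibility condition. This makes the graph argument short, and insensitive to the size of $h$. None of the graph estimates in the above papers is assumed.

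We end with an application to a problem of Waring's type.

\begin{corollary}
Let $k\geq 2$. Every sufficiently large integer $h$ can be written as $x_1\cdots x_k+y_1\cdots y_k$, where each of the $2k$ variables is an integer equal to
$$
(h/2)^{1/k}\left(1+O\left((\log h)^{-1/(1000k)}\right)\right).
$$
\end{corollary}

Indeed, take $X=h/2$, take the balanced shapes, and let all the intervals be $[1-\delta,1+\delta]$ with $\delta=(\log X)^{-1/(1000k)}$. Then $\mathfrak{J}(2)\gg\delta^{2k-1}$, and the main term exceeds the error. For comparison, the two summands have no prime factor above $h^{1/k}$. The exponents obtained for this weaker property by Balog \cite{B} and by Jain \cite{J} are $4/(9\sqrt{e})+\varepsilon$ and $103/(256\sqrt{e})+\varepsilon$.

\section{The set up}
\label{sec-setup}

Put $L=\log X$ and $\kappa=\max\{k,k'\}$. We may assume that $|h|\ll X$, since otherwise both $R(\M,\N)$ and $\mathfrak{J}(h/X)$ vanish. By a \emph{weight} we mean a smooth unimodal function $U$, supported in $[1/3,3]$, with $0\leq U\leq 1$ and $U^{(j)}\ll_j L^j$. For weights $U_i$ and $U_j'$ we set
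$$
S(\M,\N)=\sum_{x_1\cdots x_k+\eta y_1\cdots y_{k'}=h}\;\prod_i U_i\left(\frac{x_i}{M_i}\right)\prod_j U_j'\left(\frac{y_j}{N_j}\right).
$$
We define $\mathfrak{J}_U$ like $\mathfrak{J}$, with the weights in place of the indicator functions of the intervals.

\begin{lemma}
\label{lem-smooth}
Suppose that $\mathfrak{S}(h)\ll(\log L)^{O(1)}$, and that for all weights we have
$$
S(\M,\N)=\mathfrak{S}(h)\mathfrak{J}_U(h/X)X+O(XL^{-1/500}).
$$
Then Theorem~\ref{mthm} holds.
\end{lemma}

\begin{proof}
The indicator function of each interval lies between two weights which agree with it outside a set of measure $O(1/L)$. So $R(\M,\N)$ lies between two sums $S(\M,\N)$. In the singular integral we can solve the equation for any one of the variables, with a bounded Jacobian. Hence, on changing one weight at a time and solving for a different variable, we get $\mathfrak{J}_U=\mathfrak{J}+O(1/L)$.
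\end{proof}

Let $Y=X^{1/(10(k+k'))}$, and consider the unbalanced shapes
$$
\M^\circ=(XY^{1-k},Y,\dots,Y),\qquad \N^\circ=(XY^{1-k'},Y,\dots,Y).
$$
We write
\begin{equation}
\label{split}
S(\M,\N)=\mathcal{M}+\mathcal{E},\qquad \text{where}\quad \mathcal{M}=S(\M^\circ,\N^\circ).
\end{equation}

We will quote four results. Hooley's function $\Delta_\kappa(n)$ is the maximum, over real $u_1,\dots,u_{\kappa-1}$, of the number of tuples $(e_1,\dots,e_{\kappa-1})$ with $e_1\cdots e_{\kappa-1}\mid n$ and $u_i<\log e_i\leq u_i+1$. For coprime $m$ and $n$ the definition gives
\begin{equation}
\label{delta}
\Delta_\kappa(n)\leq\Delta_\kappa(mn)\leq d_\kappa(m)\Delta_\kappa(n).
\end{equation}

\begin{itemize}
\item[(A)] (Hall and Tenenbaum \cite{HT1}, \cite{HT2}.) For every $\varepsilon>0$ we have
$$
\sum_{n\leq x}\Delta_\kappa(n)\ll_\varepsilon x(\log x)^\varepsilon .
$$

\item[(B)] (Nair and Tenenbaum \cite{NT}, in the uniform version of Henriot \cite{He}.) Let $F_1,F_2\geq 0$ satisfy $F_i(mn)\leq d_C(m)F_i(n)$ for coprime $m$ and $n$, with $C$ fixed. Then for $0<|h|\ll X$ we have
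$$
\sum_{\substack{1\leq n,n'\ll X\\ n+\eta n'=h}}F_1(n)F_2(n')\ll \frac{X(\log L)^{O(1)}}{L^2}\sum_{n\leq X^2}\frac{F_1(n)}{n}\sum_{n\leq X^2}\frac{F_2(n)}{n}.
$$

\item[(C)] (Gallagher \cite{G}.) For $T\geq 1$ we have
$$
\sum_{\chi\bmod q}\int_{-T}^T\Bigl|\sum_{n\leq N}a_n\chi(n)n^{-it}\Bigr|^2\mathrm{d}t\ll (qT+N)\sum_{n\leq N}|a_n|^2 .
$$

\item[(D)] (OpenAI \cite{OA-qrh}.) No Dirichlet $L$-function has a zero with $\mathrm{Re}(s)>7/8$.
\end{itemize}

All our sieving will be done with the following form of Brun's truncation. We always apply it with
$$
J=\lceil L^{3/5}\rceil .
$$

\begin{lemma}
\label{lem-brun}
Consider finitely many events. For a set $S$ of them, let $\1_S$ indicate that every event in $S$ occurs. Let $\Phi$ be a function of the set of events which occur, with $|\Phi|\leq 1$. Then there are constants $c_S$, with $|c_S|\leq 2^{|S|}$, such that
$$
\Bigl|\Phi-\sum_{|S|<J}c_S\1_S\Bigr|\leq 3^J\sum_{|S|=J}\1_S .
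$$
\end{lemma}

\begin{proof}
M\"obius inversion gives $\Phi=\sum_S c_S\1_S$ with $|c_S|\leq 2^{|S|}$. Suppose exactly $\nu$ events occur. If $\nu<J$ the left side vanishes. Otherwise we use $\binom{\nu}{j}\leq\binom{\nu}{J}\binom{J}{j}$ to bound it by $1+\sum_{j<J}2^j\binom{\nu}{j}\leq 3^J\binom{\nu}{J}$.
\end{proof}

\noindent
\textbf{Notation:} The letters $p$ and $\ell$ denote primes. A \emph{progression} is a finite arithmetic progression of integers. A function on a set of integers is extended by zero to all rational numbers. An integer $r$, depending only on $\kappa$, will be fixed in Section~\ref{sec-error}. Implied constants may depend on $\kappa$ and $r$, and $X$ is large in terms of both.

\section{The main term $\mathcal{M}$}
\label{sec-main}

For the unbalanced shapes the equation is linear in two long variables, and it has small coefficients. So the count is elementary.

\begin{proposition}
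\label{prop-main}
We have $1\ll\mathfrak{S}(h)\ll(\log L)^{O(1)}$, and
$$
\mathcal{M}=\mathfrak{S}(h)\mathfrak{J}_U(h/X)X+O(XY^{-1/5}).
$$
\end{proposition}

\begin{proof}
If $d$ divides a product of $j$ integers, then $d$ is a product of divisors of those integers. Hence $\gamma_j(d)\leq d_j(d)/d$. Also $|c_d(h)|\leq(d,h)$. So the series converges absolutely. Its Euler factor at $p$ is $1+O(1/p)$ if $p\mid h$, and $1+O(1/p^2)$ otherwise. This gives the upper bound. Next we note the identity
\begin{equation}
\label{ram}
\sum_{d\mid e}c_d(h)=e\,\1_{e\mid h}.
\end{equation}
It shows that the Euler factor is the expectation of $e\1_{e\mid h}$, where $e$ is the greatest common divisor of a product of $k-1$, and a product of $k'-1$, independent uniform $p$-adic integers. So the factor is at least $1-\gamma_{k-1}(p)\gamma_{k'-1}(p)$, which is positive and is $1+O(1/p^2)$. This gives the lower bound.

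Now fix the $\nu=k+k'-2$ short variables, and put $u=x_2\cdots x_k$, $v=y_2\cdots y_{k'}$ and $e=(u,v)$. The equation $ux_1+\eta vy_1=h$ is soluble only if $e\mid h$, and then $y_1$ runs over one class modulo $u/e$. The summand has bounded variation in $y_1$. So we can replace the sum over $y_1$ by an integral at a cost of $O(1)$. We get
$$
\mathcal{M}=\frac{X}{Y^\nu}\sum_{x_2,\dots,y_{k'}}e\,\1_{e\mid h}\;\Phi\left(\frac{x_2}{Y},\dots,\frac{y_{k'}}{Y}\right)+O(Y^\nu),
$$
where, with $u^*=x_2^*\cdots x_k^*$ and $v^*=y_2^*\cdots y_{k'}^*$,
$$
\Phi(x_2^*,\dots,y_{k'}^*)=\frac{1}{u^*}\prod_{i\geq2}U_i(x_i^*)\prod_{j\geq2}U_j'(y_j^*)\int U_1\left(\frac{h/X-\eta v^*y}{u^*}\right)U_1'(y)\,\mathrm{d}y .
$$
The function $\Phi$ has gradient $O(L)$, and its integral is $\mathfrak{J}_U(h/X)$. We insert \eqref{ram}. For $d\leq Y^{1/4}$ we split the variables into classes modulo $d$, and find that
$$
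\frac{1}{Y^\nu}\sum_{d\mid u,\ d\mid v}\Phi=\gamma_{k-1}(d)\gamma_{k'-1}(d)\mathfrak{J}_U(h/X)+O(Ld/Y).
$$
For larger $d$ the divisor bound shows that the left side is $O(X^\varepsilon d^{-2})$. Since
$$
\sum_{d>Y^{1/4}}(d,h)d^{\varepsilon-2}\ll X^{2\varepsilon}Y^{-1/4},
$$
we may discard these $d$, and then complete the series.
\end{proof}

It remains to show that $\mathcal{E}\ll XL^{-1/500}$.

\section{A sketch of the proof}

Nothing in this section is used later. We change one shape at a time. Let $G(n)$ be the difference of the numbers of factorizations of $n$ in two boxes of different shapes, and let $F(n')$ count the factorizations of $n'$ in a third box. We need to bound $\sum G(n)F(n')$ over $n+\eta n'=h$. The two boxes have the same local densities, so $G$ has mean zero on progressions.

Both functions are bounded by Hooley's $\Delta$-function, whose average is $L^{o(1)}$. This allows us to assume that $n=bm'$ and $n'=apm$. Here $a$ and $b$ are products of $r$ small primes, and $p$ is a prime of size $P=\exp(L^{c})$, much larger than $ab$. Separating the variables costs a power of $L$. We are left with the equation
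$$
apm+h=bm',
$$
with coefficients $f(m)$ and $g(m')$, and we have to save a large power of $L$.

We view the equation $az+h=bm'$ as a bipartite graph, and we attach to each vertex a list of about $K=L^{1/3}$ primes for each of the $2r$ small factors. Passing along an edge, we drop $a$ from the list and pick up $b$. This has two effects. The product of a vertex and its list changes by only a small multiple of $h$, so a walk stays in a small set. Moreover there are $K^r$ choices at each step, and no two of them are congruent modulo a prime of size $P$.

Two applications of the Cauchy inequality lead to paths with four edges, whose shifts are $p_1h$, $ph$, $ph$ and $p_2h$. The inner vertices are divisible by $p$. We write the indicator of this condition as $1/p$ plus a function of mean zero, and this splits the sum as $\cD+\cO$.

In $\cD$ the shift $ph$ is a free variable. Summing over it averages the rest of the path along progressions of length nearly $P$. The sum over $p_1$ is then enough to give cancellation, by Dirichlet polynomials. We save $K^r$, the limit being set by a diagonal.

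For $\cO$ we count closed walks. A prime with a mean zero factor has to occur twice. But a walk can return to an earlier prime only from one residue class, and this forces one choice out of $K^r$ at the preceding step. So we save about $K^{r/2}$. In all we save about $K^{r/8}$, which is enough if $r$ is large.

\section{The error $\mathcal{E}$: extracting small primes}
\label{sec-error}

\begin{proposition}
\label{prop-error}
For any shapes $\M$, $\M'$ and $\N$ we have
$$
S(\M,\N)-S(\M',\N)\ll XL^{-1/500}.
$$
\end{proposition}

In this section we reduce this to a bilinear estimate. Let $\vartheta=1/200$. For a power of two $E$, the \emph{block} $[E]$ is the set of primes in $(E,2E]$ which do not divide $h$. We define three families of blocks by
$$
\cR_1:\ L^{\vartheta}\leq\log E<L^{2\vartheta},\qquad
\cR_2:\ L^{2\vartheta}\leq\log E<L^{3\vartheta},
$$
$$
\cR_3:\ L^{4\vartheta}\leq\log E<L^{5\vartheta}.
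$$
Since $h$ has $O(L)$ prime factors, Mertens' theorem shows that $\sum 1/\ell=\vartheta\log L+O(1)$ over the primes of each family.

A \emph{configuration} consists of $r$ distinct blocks $\cA_1,\dots,\cA_r$ of $\cR_1$, of $r$ distinct blocks $\cB_1,\dots,\cB_r$ of $\cR_2$, and of one block $\cP=[P]$ of $\cR_3$. Let $\cA$ be the set of products $\ell_1\cdots\ell_r$ with $\ell_i\in\cA_i$. Let $A$ be the product of the corresponding numbers $E$, and let $W$ be the product of all the primes in the $\cA_i$. Define $\cB$, $B$ and $W'$ in the same way from the $\cB_i$. Then $|\cA|\leq A$, $|\cB|\leq B$ and
\begin{equation}
\label{sizes}
ABL=P^{o(1)},\qquad \log P\leq L^{1/40}.
\end{equation}

Let $\alpha$ and $\beta$ be functions on $\cA$ and $\cB$ bounded by $1$, and let $\tau$ be real with $|\tau|\leq L^2$. Let $f(m)$ and $g(m)$ be functions on $\mathbb{Z}$ which are $O(d_\kappa(|m|))$. We suppose that $f$ is supported on $|m|\ll X/(AP)$ with $(m,W)=1$, and that $g$ is supported on $|m|\ll X/B$ with $(m,W')=1$. We set
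$$
\cT=\sum_{a\in\cA}\sum_{b\in\cB}\sum_{p\in\cP}\alpha(a)\beta(b)p^{i\tau}\sum_{apm+h=bm'}f(m)g(m').
$$

\begin{proposition}
\label{prop-T}
Suppose that for all $a\in\cA$, $b\in\cB$ and all progressions $\cJ$ we have
\begin{equation}
\label{hyp}
\sum_{\substack{z\in\cJ\\(z,W)=1}}g\left(\frac{az+h}{b}\right)\ll X\exp(-L^{1/2}).
\end{equation}
Then $\cT\ll XL^{\kappa^2+1-r/24}$.
\end{proposition}

This will be proved in the remaining sections. Let us call a block \emph{simple} for $n$ if exactly one of its primes divides $n$, and it does so to the first power.

\begin{lemma}
\label{lem-typical}
Let $\mathfrak{s}(n)$ be the number of blocks of a given family $\cR_i$ which are simple for $n$. Then
$$
\sum_{\substack{1\leq n,n'\ll X,\ n+\eta n'=h\\ \min\{\mathfrak{s}(n),\mathfrak{s}(n')\}<r}}\Delta_\kappa(n)\Delta_\kappa(n')\ll XL^{-\vartheta/2+\varepsilon}.
$$
\end{lemma}

\begin{proof}
By symmetry consider $\mathfrak{s}(n)<r$. Then $\Delta_\kappa(n)\ll F_1(n)$, where
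$$
F_1(n)=\Delta_\kappa(n)(2\kappa)^{-\mathfrak{s}(n)}.
$$
Multiplying $n$ by $m$ changes $\mathfrak{s}(n)$ by at most $\omega(m)$. So (B) applies to $F_1$ and $F_2=\Delta_\kappa$. In view of (A), it is enough to show that
$$
\sum_{n\leq X^2}F_1(n)/n\ll L^{1-\vartheta/2+\varepsilon}.
$$

Write $n=n_1n_2$, where $n_1$ is made of the primes of the family and $n_2$ is free of them. By \eqref{delta} the last sum is at most
$$
\sum_{n_1}\frac{d_\kappa(n_1)(2\kappa)^{-\mathfrak{s}(n_1)}}{n_1}\;\sum_{n_2\leq X^2}\frac{\Delta_\kappa(n_2)}{n_2}.
$$
Let $\lambda_E\ll1/\log E$ be the sum of $1/\ell$ over $[E]$. The first factor is
$$
\prod_E\left(1+\tfrac12\lambda_E+O(\lambda_E^2)\right)\ll L^{\vartheta/2}.
$$
We also have $\sum_{n_1\leq X}1/n_1\gg L^{\vartheta}$. Indeed the complete sum has this size, and with the weights $1/n_1$ the mean of $\log n_1$ is $O(L^{5\vartheta})$. Hence by \eqref{delta} and (A) the second factor is
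$$
\ll L^{-\vartheta}\sum_{n\leq X^3}\Delta_\kappa(n)/n\ll L^{1-\vartheta+\varepsilon}. \qedhere
$$
\end{proof}

The next lemma supplies \eqref{hyp}. Fix a smooth function $U_0$, compactly supported in $(0,\infty)$, with $0\leq U_0\leq1$ and $U_0=1$ on $[2^{-r-3},3]$.

\begin{lemma}
\label{lem-hyp}
Let $B_1\cdots B_k=B$ with $B_i\geq1$, and let $\phi_i(x)=U_0(x)x^{it_i}$ with $|t_i|\leq L^2$. Let $\mathcal{K}$ be a set of positive integers defined by which of the relations $\ell\mid m$ and $\ell^2\mid m$ hold, for the primes $\ell$ of $\cR_2$. Then \eqref{hyp} holds for
\begin{equation}
\label{def-g}
g(m)=\1_{\mathcal{K}}(m)\sum_{m_1\cdots m_k=m}\Bigl\{\prod_i\phi_i\left(\frac{B_im_i}{M_i}\right)-\prod_i\phi_i\left(\frac{B_im_i}{M_i'}\right)\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
As $z$ runs over $\cJ$, the integral values $m=(az+h)/b$ form a progression $\cJ'$. If its common difference $q$ exceeds $\exp(L^{3/5})$, then \eqref{hyp} follows from the Cauchy inequality and $\sum_m|g(m)|^2\ll XL^{\kappa^2}$. So suppose that $q\leq\exp(L^{3/5})$.

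We open $g$, and sum over $(m_1,\dots,m_k)$ in two boxes. Each box has volume $O(X)$ and sides of length at least $\exp(\frac12L^{3/4})$. Consider the events $\ell\,\|\,m$ and $\ell^2\mid m$ for the primes $\ell$ of $\cR_2$, and the events $\ell\,\|\,bm-h$ and $\ell^2\mid bm-h$ for $\ell\mid W$. On $\cJ'$ the conditions $m\in\mathcal{K}$ and $(z,W)=1$ are determined by these events. The two events attached to one prime are exclusive. Each has density at most $k/\ell$ among the tuples modulo $\ell^2$, so the densities add up to $O(\log L)$.

We apply Lemma~\ref{lem-brun}. There are at most $\exp(L^{2/3})$ sets $S$ with $|S|\leq J$, and each $\1_S$ has period at most $\exp(L^{2/3})$. This is smaller than the sides of the boxes. So the error in that lemma contributes
$$
\ll X\,(O(\log L))^J/J!\ll X\exp(-L^{3/5}).
$$

In the other terms we fix $S$, and we fix the $m_i$ modulo $Q$, the product of $q$ and the period of $\1_S$. What is left is the sum of the expression in braces in \eqref{def-g}, over a translate of $Q\mathbb{Z}^k$, with $m_1\cdots m_k$ restricted to an interval. Each of the two products, with this restriction, has variation $O(L^2)$ in each variable. We replace the sums by integrals, one at a time, at a cost of $O(XL^2\exp(-\frac12L^{3/4}))$. The two integrals are equal, by the substitution $m_i\mapsto m_iM_i'/M_i$, since $\prod M_i=\prod M_i'$. So they cancel. The number of terms and the coefficients $c_S$ are $\exp(O(L^{2/3}))$, and this proves \eqref{hyp}.
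\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-error}]
The difference equals $\sum_{n+\eta n'=h}G(n)F(n')$, where
$$
G(n)=\sum_{x_1\cdots x_k=n}\Bigl\{\prod_iU_i\left(\frac{x_i}{M_i}\right)-\prod_iU_i\left(\frac{x_i}{M_i'}\right)\Bigr\},
$$
$$
F(n')=\sum_{y_1\cdots y_{k'}=n'}\prod_jU_j'\left(\frac{y_j}{N_j}\right).
$$
Both functions are $O(\Delta_\kappa)$. Since $\vartheta/2>1/500$, Lemma~\ref{lem-typical} allows us to assume that $n$ has at least $r$ simple blocks in $\cR_2$, and that $n'$ has at least $r$ in each of $\cR_1$ and $\cR_3$.

We sort the terms according to the first $r$ simple blocks of $n'$ in $\cR_1$, the first $r$ simple blocks of $n$ in $\cR_2$, and the first simple block of $n'$ in $\cR_3$. These form a configuration, and there are $O(L^{5\vartheta r+1})$ configurations. For a given one, the integers that occur are exactly
$$
n=bm',\qquad n'=apm,
$$
with $a\in\cA$, $b\in\cB$, $p\in\cP$, $m'\in\mathcal{K}$ and $m\in\mathcal{K}'$, and these representations are unique. Here $\mathcal{K}$ is the set of positive integers which are coprime to $W'$, and which have no simple block in $\cR_2$ below the last of the $\cB_i$. The set $\mathcal{K}'$ is defined similarly from the $\cA_i$ and $\cP$. Neither set depends on $a$, $b$ or $p$.

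As $b$ is square-free and coprime to $m'$, a factorization of $bm'$ consists of a factorization $m'=m_1\cdots m_k$ and an assignment of the blocks $\cB_j$ to the $k$ variables. Fix one of the $O(1)$ assignments. Then $x_i=b_im_i$ with $B_i\leq b_i\leq2^rB_i$, where $B_i$ is the product of the numbers $E$ assigned to $x_i$. By Mellin inversion
$$
U_i\left(\frac{b_im_i}{M_i}\right)=U_0\left(\frac{B_im_i}{M_i}\right)\int_{\mathbb{R}}\tilde U_i(t)\left(\frac{b_i}{B_i}\right)^{it}\left(\frac{B_im_i}{M_i}\right)^{it}\mathrm{d}t,
$$
where $\tilde U_i(t)\ll_j\min\{1,(L/|t|)^j\}$. The same formula holds with $M_i'$, and we treat $F(apm)$ in the same way. By the Cauchy inequality and the moments of the divisor functions, the sum under the integrals is always $O(XL^{O(1)})$. So we can restrict every integral to $|t|\leq L^2$, at a cost smaller than $X$ times any given power of $1/L$.

We now have $k+k'$ integrals, of total mass $O(L^{2\kappa})$, of sums over $bm'=h-\eta apm$. On replacing $m$ by $-\eta m$, each sum takes the form $\cT$, with $g$ as in \eqref{def-g}. By Lemma~\ref{lem-hyp} and Proposition~\ref{prop-T} the total is
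$$
\ll XL^{\kappa^2+2\kappa+2+r/40-r/24}.
$$
We choose $r=60(\kappa^2+2\kappa+3)$, and this is $O(X/L)$.
\end{proof}

\section{The bilinear sum $\cT$: lifting to a graph}
\label{sec-graph}

We begin the proof of Proposition~\ref{prop-T}. Put
$$
H=P^{1/1000},\qquad K=\lceil L^{1/3}\rceil .
$$
Let $g_0$ be the restriction of $g$ to the set where $|g|>H$. A sufficiently high moment of $d_\kappa$ gives
$$
\sum_m|g_0(m)|\leq\sum_m|g_0(m)|^2\ll XP^{-3000}.
$$
By the Cauchy inequality for each $(a,b,p)$, the contribution of $g_0$ to $\cT$ is $O(X/P)$. So we replace $g$ by $g-g_0$. From now on $|g|\leq H$, and \eqref{hyp} holds with $XP^{-3000}$ on the right.

A \emph{core} is a square-free integer $q$ composed of $K-1$ primes from each of the $2r$ blocks $\cA_i$ and $\cB_i$. A \emph{left list} is a product $qa$ with $a\in\cA$ coprime to $q$, and a \emph{right list} is a product $qb$ with $b\in\cB$ coprime to $q$. Each list arises in exactly $K^r$ ways. Let $C_0$ be the number of cores, and put
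$$
Z=C_0XK^{-r}.
$$
Then there are at most $ZA/X$ left lists and at most $ZB/X$ right lists. The number $C_1$ of cores coprime to $ab$ is the same for all $(a,b)$. We have $C_1\geq C_0/2$, since each block has more than $K^2$ elements.

A \emph{left vertex} is a pair $(x,\Lambda)$, where $\Lambda$ is a left list and $x$ is an integer coprime to $W$. A \emph{right vertex} is a pair $(x',\Lambda')$, where $\Lambda'$ is a right list and $x'$ is coprime to $W'$. For an integer $t$, we join $(x,qa)$ to $(x',qb)$ by an \emph{edge of shift $t$} if
\begin{equation}
\label{edge}
ax+t=bx'.
\end{equation}
We give this edge the weight $K^{-r}\alpha(a)\beta(b)$. Let $V_t$ be the operator with this matrix, from $\ell^2$ of the right vertices to $\ell^2$ of the left vertices. All norms are taken with counting measure.

In \eqref{edge}, $b$ is the part of $ax+t$ composed of primes dividing $W'$. So a left vertex, together with a choice of $a$ dividing its list, lies on at most one edge of shift $t$. The same holds for a right vertex and a choice of $b$. Hence the absolute row sums and column sums of $V_t$ are at most $1$, and $\|V_t\|\leq1$.

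For $p\in\cP$ let $D_p$ be the isometry $(D_p\phi)(x,\Lambda)=\phi(x/p,\Lambda)$, on either side of the graph. Then $\Pi_p=D_pD_p^*$ is multiplication by $\1_{p\mid x}$. Along an edge of shift $ph$ we have $p\mid x$ if and only if $p\mid x'$. It follows that
\begin{equation}
\label{commute}
D_pV_h=V_{ph}D_p .
\end{equation}

We regard $g$ as a function on the right vertices which does not depend on the list. Thus
\begin{equation}
\label{norm-g}
\|g\|^2\ll ZL^{\kappa^2}.
\end{equation}
We define functions on the left vertices by
$$
v=V_hg,\qquad w=\sum_{p\in\cP}p^{-i\tau}D_pv,\qquad w_p=w-p^{-i\tau}D_pv .
$$
The function $v(z,\Lambda)$ is bounded by $H$, and it is supported on $0<|z|\leq X$. A non-zero integer of size at most $X^2$ has at most $L$ prime factors in $\cP$. Therefore
\begin{equation}
\label{norm-w}
|w|\leq LH,\qquad \|w\|^2\leq LP\|g\|^2 .
\end{equation}
Finally we set
$$
\cD=\sum_{p\in\cP}\frac1p\,\|V_{ph}^*w_p\|^2,\qquad
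\cO=\sum_{p\in\cP}\left\langle\left(\Pi_p-\frac1p\right)V_{ph}^*w_p,\;V_{ph}^*w_p\right\rangle .
$$

\begin{lemma}
\label{lem-cauchy}
If $\cD+|\cO|\ll ZPL^{\kappa^2+1}K^{-r/2}$, then $\cT\ll XL^{\kappa^2+1}K^{-r/8}$.
\end{lemma}

\begin{proof}
Each solution of $apm+h=bm'$ counted in $\cT$ gives one edge for each core coprime to $ab$. Hence
$$
\cT=\frac{K^r}{C_1}\sum_\Lambda\sum_mf(m)\sum_{p\in\cP}p^{i\tau}v(pm,\Lambda).
$$
We have $K^r/C_1\leq2X/Z$ and $\sum_\Lambda\sum_m|f(m)|^2\ll ZL^{\kappa^2}/P$. So the Cauchy inequality gives
\begin{equation}
\label{first-cauchy}
|\cT|^2\ll\frac{X^2L^{\kappa^2}}{ZP}\,\mathcal{Q},\qquad
\mathcal{Q}=\sum_\Lambda\sum_{m\in\mathbb{Z}}\Bigl|\sum_{p\in\cP}p^{i\tau}v(pm,\Lambda)\Bigr|^2 .
\end{equation}
We open the square. The diagonal is at most $L\|v\|^2\leq L\|g\|^2$. In the term
$$
(p_1/p)^{i\tau}\,v(p_1m,\Lambda)\overline{v(pm,\Lambda)},\qquad p_1\neq p,
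$$
we put $z=p_1m$, so that $pm=pz/p_1$, and we sum over $p_1$ first. Using \eqref{commute} we find that the off-diagonal equals
$$
\sum_{p\in\cP}p^{-i\tau}\langle v,D_p^*w_p\rangle=\sum_{p\in\cP}p^{-i\tau}\langle g,D_p^*V_{ph}^*w_p\rangle .
$$
By the Cauchy inequality the square of its absolute value is at most
$$
P\|g\|^2\sum_{p\in\cP}\|\Pi_pV_{ph}^*w_p\|^2=P\|g\|^2(\cD+\cO).
$$
So $\mathcal{Q}\ll ZPL^{\kappa^2+1}K^{-r/4}$ by \eqref{norm-g}, and we insert this in \eqref{first-cauchy}.
\end{proof}

\section{Bounding $\cD$: summing over the shift}
\label{sec-D}

\begin{proposition}
\label{prop-D}
We have $\cD\ll ZPL^{\kappa^2+1}K^{-r}$.
\end{proposition}

We need two lemmas. The first is the only place where (D) is used.

\begin{lemma}
\label{lem-primes}
Let $\chi$ be a character of modulus at most $X^2$, and let $|t|\leq X^3$. Then
$$
\sum_{p\in\cP}\chi(p)p^{-it}\ll P^{9/10}+\frac{\delta_\chi P}{1+|t|},
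$$
where $\delta_\chi=1$ if $\chi$ is principal, and $\delta_\chi=0$ otherwise.
\end{lemma}

\begin{proof}
By (D) and the partial fraction expansion over the zeros, we have
$$
\frac{L'}{L}(s,\chi)+\frac{\delta_\chi}{s-1}\ll\log X
$$
for $\mathrm{Re}(s)\geq8/9$ and $|\mathrm{Im}(s)|\leq2X^3$. We apply Perron's formula of height $P$ to $-(L'/L)(s+it,\chi)$, and move the contour to $\mathrm{Re}(s)=8/9$. For $P\leq y\leq2P$ this gives
$$
\sum_{p\leq y}\chi(p)p^{-it}\log p=\delta_\chi\frac{y^{1-it}}{1-it}+O\left(P^{8/9}(\log X)^2\right).
$$
We now use partial summation, and remove the $O(\log X)$ primes dividing $h$.
\end{proof}

\begin{lemma}
\label{lem-mr}
Let $\gamma=1/25$, and let $1\leq q\leq XP^\gamma$ have no prime factor in $\cP$. Let $\psi$ be a function on $\mathbb{Z}$ with
$$
|\psi(x)|\leq1,\qquad|\psi(x+q)-\psi(x)|\leq P^{\gamma-1}.
$$
Let $u(z)$ be bounded by $1$ and supported on $0<|z|\leq X$. Suppose that the sum of $u$ over every progression is $O(XP^{-1000})$. Then
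$$
\sum_{p\in\cP}p^{-i\tau}\sum_zu(z)\psi(pz)\ll XP^{1-\gamma}.
$$
\end{lemma}

\begin{proof}
By symmetry we need only treat $z>0$. Put $T=XP^{2\gamma}/q$, so that $T\geq1$. For a class $c$ modulo $q$ and a real $\xi$, let $\psi_c(\xi)$ be the value of $\psi$ at the largest integer of that class which does not exceed $\exp(\xi)$. If $0<x\leq2PX$ and $\log x\leq\xi\leq\log x+1/T$, then
$$
0\leq \exp(\xi)-x\leq4qP^{1-2\gamma}.
$$
So $\psi_c(\xi)=\psi(x)+O(P^{-\gamma})$ for $c\equiv x$. We average this over $\xi$. Up to an error $O(XP^{1-\gamma})$, our sum is then bounded by
$$
\sum_{c\bmod q}\int_0^{2L}|S_c(\xi)|\,\mathrm{d}\xi,\qquad
S_c(\xi)=T\sum_{\substack{pz\equiv c\bmod q\\ \xi-1/T\leq\log pz\leq\xi}}p^{-i\tau}u(z).
$$

We group the classes by $e=(c,q)$. Then $z=ez_1$, and $pz_1$ lies in a reduced class modulo $q/e$. By the Cauchy inequality, the orthogonality of characters and Plancherel's theorem, these classes contribute $O((LI_e)^{1/2})$, where
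$$
I_e=\sum_{\chi\bmod q/e}\int_{\mathbb{R}}\Bigl|\sum_{p\in\cP}\chi(p)p^{-i(t+\tau)}\Bigr|^2|G_e(\chi,t)|^2\min\left\{1,\frac{T^2}{t^2}\right\}\mathrm{d}t
$$
and $G_e(\chi,t)=\sum_{z_1\geq1}u(ez_1)\chi(z_1)z_1^{-it}$.

By (C) and a dyadic decomposition, the same expression without the sum over $p$ is $O(P^{2\gamma}X^2/e^2)$. Its part with $|t|>TP$ is $O(P^{2\gamma-1}X^2/e^2)$, and there we bound the sum over $p$ trivially. For $|t|\leq TP$, Lemma~\ref{lem-primes} bounds the sum over $p$ by $O(P^{9/10})$, unless $\chi$ is principal and $|t|\leq P^{1/10}$. So outside this exceptional range the contribution to $I_e$ is $O(P^{9/5+2\gamma}X^2/e^2)$. Summing over $e$, we get
$$
\ll L^{3/2}XP^{9/10+\gamma}\ll XP^{1-\gamma}.
$$

In the exceptional range we remove the coprimality by M\"obius inversion. The hypothesis on $u$ and partial summation give
$$
G_e(\chi_0,t)\ll X\sum_{e'\mid q}\min\left\{P^{-999},\frac1{ee'}\right\}\leq XP^{-999\vartheta}\sum_{e'\mid q}(ee')^{\vartheta-1}.
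$$
Since $q$ has $O(L)$ prime factors, we have
$$
\sum_{e\mid q}e^{\vartheta-1}\leq\exp(O(L^\vartheta))=P^{o(1)}.
$$
Also $999\vartheta>4$. So this range contributes $O(X)$ in all.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-D}]
We have $\|w-w_p\|\leq\|g\|$. So we may replace $w_p$ by $w$, at the cost of a factor $2$ and a term $O(\|g\|^2)$. By positivity we then replace $p$ by a general integer $j$, and we drop the condition $(x',W')=1$. Let $\omega\geq0$ be a fixed Lipschitz function, supported in $[0,3]$, with $\omega\geq1$ on $[1,2]$. We have to bound
$$
\frac{1}{PK^{2r}}\sum_j\omega\left(\frac jP\right)\sum_{\Lambda'}\sum_{x'\in\mathbb{Z}}\Bigl|\sum_{\substack{b\in\cB\\ b\mid\Lambda'}}\;\sum_{\substack{a\in\cA\\(a,\Lambda')=1}}\overline{\alpha(a)\beta(b)}\;w\left(\frac{bx'-jh}{a},\frac{\Lambda'a}{b}\right)\Bigr|^2 .
$$
We open the square, and denote the two pairs of variables by $(a,b)$ and $(a_1,b_1)$.

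First let $b=b_1$. As $w(x,\Lambda)$ is supported on $(x,W)=1$, we must have $a=a_1$. Given the left vertex $(x,\Lambda)$ and the pair $(a,b)$, we need $b\mid ax+jh$. Since $(b,h)=1$, this holds for $O(P/b)$ values of $j$. There are $K^r$ choices of $a\mid\Lambda$, and $\sum_b1/b\leq1$. So these terms contribute $O(K^{-r}\|w\|^2)$. By \eqref{norm-g} and \eqref{norm-w}, this is the bound in the proposition.

Now fix $\Lambda'$, $a$, $a_1$ and $b\neq b_1$, and put $\Lambda=\Lambda'a/b$. We use $x=(bx'-jh)/a$ as a variable in place of $x'$. Apart from $K^{-2r}$ and the coefficients $\alpha$ and $\beta$, the sum over $j$ and $x'$ is
\begin{equation}
\label{off}
\sum_xw(x,\Lambda)\psi(x)=\sum_{p\in\cP}p^{-i\tau}\sum_zv(z,\Lambda)\psi(pz),
\end{equation}
where
$$
\psi(x)=\frac1P\sum_{j:\ b\mid ax+jh}\omega\left(\frac jP\right)\overline{w}\left(\frac{b_1(ax+jh)/b-jh}{a_1},\frac{\Lambda'a_1}{b_1}\right).
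$$
Consider the translation
$$
(x,j)\longmapsto(x+(b-b_1)h,\ j+ab_1).
$$
It increases $ax+jh$ by $abh$. So it preserves both the divisibility condition and the argument of $\overline{w}$. Hence, with $q=|(b-b_1)h|$, we have
$$
\psi(x)\ll LH,\qquad\psi(x+q)-\psi(x)\ll LH\,\frac{AB}{P}.
$$
By \eqref{sizes} we have $q\leq XP^\gamma$. Also $q$ has no prime factor in $\cP$, because $0<|b-b_1|<P$.

For $(z,W)=1$, the value $v(z,\Lambda)$ is a combination of values $g((a'z+h)/b')$, with fixed coefficients of total mass at most $B$. So \eqref{hyp} shows that the sum of $v(z,\Lambda)$ over any progression is $O(BXP^{-3000})$. After normalizing $v$ and $\psi$ we can therefore apply Lemma~\ref{lem-mr}. It shows that \eqref{off} is $O(LH^2XP^{1-\gamma})$.

There are at most $ZB/X$ lists $\Lambda'$, at most $K^{2r}$ pairs $(b,b_1)$, and at most $A^2$ pairs $(a,a_1)$. So the terms with $b\neq b_1$ contribute
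$$
\ll ZA^2BLH^2P^{1-\gamma}\ll ZP^{1-\gamma/2},
$$
which is smaller than required.
\end{proof}

We can now finish the proof of Theorem~\ref{mthm}, granted Proposition~\ref{prop-O} of the next section. That proposition and Proposition~\ref{prop-D} give the hypothesis of Lemma~\ref{lem-cauchy}. Since $K\geq L^{1/3}$, Proposition~\ref{prop-T} follows, and with it Proposition~\ref{prop-error}. Multiplying \eqref{eq} by $\eta$ interchanges the roles of the two products, so the shape $\N$ can be changed as well. Hence $\mathcal{E}\ll XL^{-1/500}$. The theorem follows from \eqref{split}, Proposition~\ref{prop-main} and Lemma~\ref{lem-smooth}.

\section{A problem on closed walks}
\label{sec-trace}

It remains to bound the sum $\cO$ defined in Section~\ref{sec-graph}. No cancellation in $g$ is needed here.

\begin{proposition}
\label{prop-O}
We have $\cO\ll ZPL^{\kappa^2+1}K^{-r/2}$.
\end{proposition}

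By a \emph{state} we mean a triple $\iota=(m,\Lambda,p)$, where $(m,\Lambda)$ is a right vertex and $p\in\cP$. For a function $\phi$ on the states we define
$$
\mathcal{U}_p\phi=V_{ph}^*\sum_{p_1\in\cP\setminus\{p\}}V_{p_1h}D_{p_1}\phi(\cdot,\cdot,p_1),\qquad
\mathfrak{B}=\sum_{p\in\cP}\mathcal{U}_p^*\left(\Pi_p-\frac1p\right)\mathcal{U}_p .
$$
Then $\mathfrak{B}$ is a bounded self-adjoint operator. By \eqref{commute} we have $\cO=\langle\mathfrak{B}\phi,\phi\rangle$ for the function $\phi(m,\Lambda,p)=p^{-i\tau}g(m)$. This function is bounded by $H$, it satisfies $\|\phi\|^2\ll ZPL^{\kappa^2}$, and it is supported on $|m|\leq X_0$ for an integer $X_0\asymp X/B$. Put
$$
s=\lceil K\log P\rceil,\qquad\text{so that}\qquad s\log P\leq L^{2/5}
$$
by \eqref{sizes}.

Let us describe the matrix of $\mathfrak{B}^{2s}$. An entry in the column of the state $(m,\Lambda_0,p_0)$ is a sum over primes $p_1,\dots,p_{4s}$ of $\cP$ with $p_i\neq p_{i-1}$, and over walks
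$$
(x_0,\Lambda_0),\ (x_1,\Lambda_1),\ \dots,\ (x_{8s},\Lambda_{8s})
$$
with $x_0=p_0m$. The vertices are alternately right and left. The shifts of the edges are $h$ times
$$
p_0,\ p_1,\ p_1,\ p_2,\ p_2,\ \dots,\ p_{4s-1},\ p_{4s-1},\ p_{4s},
$$
and the final state is $(x_{8s}/p_{4s},\Lambda_{8s},p_{4s})$. Each edge contributes its weight or the conjugate. An edge of shift $p_ih$ preserves divisibility by $p_i$. So the remaining factors can all be placed at the left vertices $x_{2i-1}$, where the prime changes from $p_{i-1}$ to $p_i$. They are
$$
\xi_i=\begin{cases}\1_{p_i\mid x_{2i-1}}-1/p_i&\text{if $i$ is odd},\\ \1_{p_i\mid x_{2i-1}}&\text{if $i$ is even},\end{cases}\qquad 1\leq i\leq4s .
$$

The \emph{type} $\sigma$ of a walk consists of the primes $p_i$ and the pairs $(a,b)$ of its edges. For given $\Lambda_0$ and $p_0$ there are at most $P^{4s}(AB)^{8s}\leq P^{5s}$ types, and the type determines all the lists. Multiplying \eqref{edge} by the core, we get
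\begin{equation}
\label{position}
\Lambda_\nu x_\nu=\Lambda_0p_0m+hn_\nu,
\end{equation}
where $n_0=0$ and the integers $n_\nu$ depend only on the type. Indeed an edge of shift $ph$ and core $q$ changes $n_\nu$ by $-pq$ when crossed from right to left, and by $pq$ when crossed from left to right.

\begin{lemma}
\label{lem-holder}
We have
$$
|\cO|^{2s}\leq\|\phi\|^{4s-2}P^{4K}\sum_{\iota:\ |m|\leq X_0}\mathfrak{B}^{2s}(\iota,\iota).
$$
\end{lemma}

\begin{proof}
Jensen's inequality for the spectral measure of $\phi$ gives
$$
|\cO|^{2s}\leq\|\phi\|^{4s-2}\langle\mathfrak{B}^{2s}\phi,\phi\rangle .
$$
Every list is a positive integer at most $P^K$, so $|n_{8s}|\leq16sP^{K+1}$. By \eqref{position} the final state is determined by the initial state together with $\Lambda_{8s}$, $p_{4s}$ and $n_{8s}$. Hence each column of $\mathfrak{B}^{2s}$ has at most $P^{3K}$ non-zero entries. The matrix is positive semi-definite, so
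$$
2|\mathfrak{B}^{2s}(\iota,\iota')|\leq\mathfrak{B}^{2s}(\iota,\iota)+\mathfrak{B}^{2s}(\iota',\iota').
$$
We sum this over the non-zero entries with $\iota$ and $\iota'$ in the support of $\phi$, and use $|\phi|^2\leq P^K$.
\end{proof}

Fix $\Lambda_0$ and $p_0$. A walk contributes to a diagonal entry only if its type is \emph{closed}, that is, if $p_{4s}=p_0$, $\Lambda_{8s}=\Lambda_0$ and $n_{8s}=0$. This does not depend on $m$.

Let $\varpi_\sigma(m)$ be $1$ if the walk of type $\sigma$ exists, and $0$ otherwise. It exists when, for every $\nu$, the right side of \eqref{position} is divisible by $\Lambda_\nu$, and the quotient is coprime to $W$ (for odd $\nu$) or to $W'$ (for even $\nu$). So $\varpi_\sigma$ is periodic modulo $(WW')^2$. We define $\xi_i(m)$ for all $m$ by reading $p_i\mid x_{2i-1}$ as
\begin{equation}
\label{lit}
p_i\mid\Lambda_0p_0m+hn_{2i-1}.
\end{equation}
It is periodic modulo $p_i$. Let $\E$ denote the average of a periodic function of $m$ over a period, and put $\Xi_\sigma=\E\prod_i\xi_i$.

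\begin{lemma}
\label{lem-crt}
For every type $\sigma$ we have
$$
\frac{1}{2X_0+1}\sum_{|m|\leq X_0}\varpi_\sigma(m)\prod_i\xi_i(m)=\Xi_\sigma\,\E\varpi_\sigma+O\left(\exp(-L^{3/5})\right).
$$
\end{lemma}

\begin{proof}
Take together the factors $\xi_i$ and the conditions at the primes dividing some $\Lambda_\nu$. They form a function bounded by $1$, with period $P^{O(s)}=X^{o(1)}$. At any other prime $\ell\mid WW'$, the condition is that $m$ avoids at most $9s$ classes modulo $\ell$. We apply Lemma~\ref{lem-brun} to the events that these conditions fail. Their densities add up to at most $9s$, as $\sum_{\ell\mid WW'}1/\ell\leq1$.

There are $X^{o(1)}$ sets $S$ with $|S|\leq J$, and each $\1_S$ has period $X^{o(1)}$. So for every function which now appears, the average over $|m|\leq X_0$ equals the average over a period, with a total error $O(X^{-1/2})$. The majorant in Lemma~\ref{lem-brun} has mean at most
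$$
(27s)^J/J!\ll\exp(-L^{3/5}).
$$
Hence the left side equals $\E(\varpi_\sigma\prod\xi_i)$ up to the stated error. This mean factors by the Chinese remainder theorem.
\end{proof}

We call an index $1\leq i\leq4s$ \emph{new} if $p_i$ differs from all of $p_0,\dots,p_{i-1}$, and \emph{old} otherwise. Put $n_{-1}=0$. We call an old index $i$ \emph{matched} if there is a $j$, with $0\leq j<i$, such that
\begin{equation}
\label{match}
p_j=p_i\qquad\text{and}\qquad n_{2i-1}\equiv n_{2j-1}\bmod p_j .
\end{equation}

\begin{lemma}
\label{lem-xi}
We have $\Xi_\sigma=0$ unless there are at least $s$ old indices. In all cases
$$
|\Xi_\sigma|\leq2^{4s}\prod_{i\ \mathrm{new}}\frac1{p_i}\;\prod_{i\ \mathrm{old}}\left(\1_{i\ \mathrm{matched}}+\frac1P\right).
$$
\end{lemma}

\begin{proof}
The mean factors over the distinct primes. If $p_i\neq p_0$, then \eqref{lit} defines exactly one class modulo $p_i$. So $\Xi_\sigma=0$ if a prime with an odd index occurs only once among $p_0,\dots,p_{4s}$. Otherwise the $2s$ odd indices all belong to repeated primes. At least half of the occurrences of a repeated prime are old, and this gives the first claim.

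For the second, bound each $|\xi_i|$ by $1/p_i$ plus the indicator of \eqref{lit}, and expand the product into $2^{4s}$ terms. Consider one term and one prime $p\neq p_0$. If no indicator belonging to $p$ has been chosen, then each occurrence of $p$ contributes $1/p$. Otherwise the first chosen indicator has mean $1/p$. The later chosen ones are compatible with it only if their indices are matched, because $p\nmid h$. In either case the new index of $p$ contributes $1/p$, and each old index contributes $1/p$ or is matched. For $p=p_0$ all the indices are old, and \eqref{lit} is the same as \eqref{match} with $j=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-O}]
Fix $\Lambda_0$ and $p_0$. The product of the edge weights depends only on the type, and it is at most $K^{-8rs}$ in absolute value. So Lemma~\ref{lem-crt} gives
\begin{equation}
\label{trace}
\frac{1}{2X_0+1}\sum_{|m|\leq X_0}\mathfrak{B}^{2s}(\iota,\iota)\leq\max_{m\in\mathbb{Z}}\sum_{\sigma:\ \varpi_\sigma(m)=1}K^{-8rs}|\Xi_\sigma|+O\left(P^{5s}\exp(-L^{3/5})\right),
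\end{equation}
where on the right we have dropped the condition that $\sigma$ is closed. The error term is $O(K^{-rs})$.

Now fix $m$, so that we are summing over actual walks from $(p_0m,\Lambda_0)$. We insert Lemma~\ref{lem-xi}. We also fix the set of old indices, which can be done in at most $2^{4s}$ ways. We build the walk in stages. At stage $i$ we cross the edges of shift $p_{i-1}h$ which lead to $x_{2i-1}$, and then we choose $p_i$. Each edge carries the factor $K^{-r}$. Since a vertex lies on at most $K^r$ edges of a given shift, the sum over any one edge is at most $1$.

If $i$ is new, then stage $i$ contributes at most $\sum_{p\in\cP}1/p\leq1$.

Suppose that $i$ is old. Then $p_i=p_j$ for one of at most $4s$ indices $j<i$, and $p_j\neq p_{i-1}$. Fix $j$, and fix the walk up to the right vertex $(x_{2i-2},\Lambda_{2i-2})$. The next edge is determined by a divisor $b\in\cB$ of $\Lambda_{2i-2}$, and
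$$
n_{2i-1}=n_{2i-2}-p_{i-1}\Lambda_{2i-2}/b .
$$
The prime $p_j$ does not divide $p_{i-1}\Lambda_{2i-2}$, and it exceeds every $b$. So different $b$ give different residues $n_{2i-1}$ modulo $p_j$. Thus \eqref{match} holds for at most one of them. Whatever the earlier choices, stage $i$ therefore contributes at most
$$
4s\left(K^{-r}+P^{-1}\right)\leq8sK^{-r}<1 .
$$

At least $s$ indices are old, and the last edge of the walk contributes at most $1$. So the right side of \eqref{trace} is $O((2^{11}sK^{-r})^s)$. We sum over the at most $ZPB/X$ pairs $(\Lambda_0,p_0)$ and apply Lemma~\ref{lem-holder}. This gives
$$
|\cO|^{2s}\ll\|\phi\|^{4s-2}\,P^{4K}\,ZP\,(2^{11}sK^{-r})^s .
$$
By the choice of $s$ we have $P^{4K/(2s)}\ll1$. Taking the $2s$-th root, and using $\|\phi\|^2\ll ZPL^{\kappa^2}$ and $s\leq L$, we obtain the stated bound.
\end{proof}

\end{document}
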